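\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\usepackage[colorlinks,linkcolor=red,citecolor=black]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\Expect}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\ee}{\mathrm{e}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Fractional Clique Decompositions via a Signed Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glock, K\"uhn, and Osthus conjectured in 2020 that a large $K_q^r$-divisible $r$-uniform hypergraph on $n$ vertices has a $K_q^r$-decomposition once its minimum $(r-1)$-degree reaches $(1-\frac{C}{q^{r-1}})n$, for some $C=C(r)>0$. In 2025, Delcourt, Lesgourgues, and Postle proved the fractional relaxation with $q^{r-1+\varepsilon}$ in place of $q^{r-1}$.

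We give a short, self-contained proof of their theorem which also removes the $\varepsilon$. We write down a distribution on cliques by inclusion--exclusion, and check that it is non-negative by the induction that proves the Lov\'asz Local Lemma. Together with a reduction of Henderson and Postle, this proves the conjecture.
\end{abstract}

\section{Introduction}

A \emph{$K_q^r$-decomposition} of an $r$-uniform hypergraph (or \emph{$r$-graph}) $G$ is a partition of its edges into copies of $K_q^r$, the complete $r$-graph on $q$ vertices. When $G=K_n^r$, this is an $(n,q,r)$-Steiner system. A decomposition can exist only if $G$ is \emph{$K_q^r$-divisible}, meaning that for $0\le i<r$, the number of edges containing any given $i$ vertices is a multiple of $\binom{q-i}{r-i}$. In 2014, Keevash~\cite{K14} showed that divisibility is sufficient when $G$ is large and complete.

How far from complete may $G$ be? Write $\delta_{r-1}(G)$ for the least number of edges containing a set of $r-1$ vertices. For triangles in graphs, the answer is given by Nash-Williams' Conjecture, recently proved by Delcourt and Postle~\cite{DP26}. For hypergraphs, the following was proposed.

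\begin{conj}[Glock, K\"uhn, and Osthus~\cite{GKO} 2020]\label{conj:GKO}
Given $r\ge 3$, there is $C>0$ such that, for all $q>r$ and all large enough $n$, every $K_q^r$-divisible $n$-vertex $r$-graph $G$ with $\delta_{r-1}(G)\ge \left(1-\frac{C}{q^{r-1}}\right)n$ has a $K_q^r$-decomposition.
\end{conj}

A \emph{fractional $K_q^r$-decomposition} gives the copies of $K_q^r$ in $G$ non-negative weights so that the copies through any one edge have total weight $1$. Let $\delta^*_{K_q^r}$ be the infimum of those $c$ for which $\delta_{r-1}(G)\ge c\,|V(G)|$ forces such a weighting to exist. Henderson and Postle reduced Conjecture~\ref{conj:GKO} to bounding this quantity.

\begin{thm}[Henderson and Postle~\cite{HP25} 2025]\label{thm:HP}
Given $r\ge 3$, there is $c>0$ such that, for all $q>r$, all $\varepsilon>0$ and all large enough $n$, every $K_q^r$-divisible $n$-vertex $r$-graph $G$ with
$\delta_{r-1}(G)\ge \max\big\{\delta^*_{K_q^r}+\varepsilon,\ 1-c/\binom{q}{r-1}\big\}\cdot n$
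has a $K_q^r$-decomposition.
\end{thm}

For graphs, Montgomery~\cite{M19} proved that $\delta^*_{K_q^2}\le 1-\frac{1}{100q}$. For hypergraphs, results of Yuster~\cite{Y07} and Dukes~\cite{D12} were improved in 2017 by Barber, K\"uhn, Lo, Montgomery, and Osthus~\cite{BKLMO}, who obtained $\delta^*_{K_q^r}\le 1-C/q^{2r-1}$. To our knowledge, the best bound to date is the following (see also the recent account in~\cite{DHLP26}), and it has no proof other than the original one.

\begin{thm}[Delcourt, Lesgourgues, and Postle~\cite{DLP25} 2025]\label{thm:DLP}
Given $r\ge 3$ and $\varepsilon\in(0,1]$, there is $C>0$ such that $\delta^*_{K_q^r}\le 1-\frac{C}{q^{r-1+\varepsilon}}$ for all $q>r$.
\end{thm}

The purpose of this paper is to give a simpler proof of Theorem~\ref{thm:DLP}. The argument yields the following stronger statement, in which we have not optimized the constants.

\begin{thm}\label{thm:Main}
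Let $q>r\ge 2$ be integers. Every $r$-graph $G$ on $n\ge r$ vertices with
\[\delta_{r-1}(G)\ge \left(1-\frac{1}{8r\,(128q)^{r-1}}\right)n\]
has a fractional $K_q^r$-decomposition. In particular, $\delta^*_{K_q^r}\le 1-\frac{C_r}{q^{r-1}}$, where $C_r:=\frac{1}{8r\cdot 128^{r-1}}$.
\end{thm}

Theorem~\ref{thm:DLP} follows with $C=C_r$ for every $\varepsilon$. We may also apply Theorem~\ref{thm:HP} with $\varepsilon=C_r/(2q^{r-1})$. Since $\binom{q}{r-1}\le q^{r-1}$, this gives the next corollary with $C=\min\{C_r/2,c\}$. We make no other use of Theorem~\ref{thm:HP}.

\begin{cor}\label{cor:Main}
Conjecture~\ref{conj:GKO} holds.
\end{cor}

The exponent $r-1$ cannot be lowered. As noted in~\cite{GKLO}, a construction of Kostochka, Mubayi, and Verstra\"ete~\cite{KMV14} gives arbitrarily large $K_q^r$-free $r$-graphs with $\delta_{r-1}(G)\ge (1-O_r(\frac{\log q}{q^{r-1}}))n$. Thus $1-\delta^*_{K_q^r}$ is now determined up to a factor $O_r(\log q)$. We do not address this remaining gap.

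\subsection{On the Proof of Delcourt, Lesgourgues, and Postle}

The proof in~\cite{DLP25} adapts Montgomery's strategy~\cite{M19} and has three stages. First, solving a linear system gives a fractional decomposition of a clique with one edge removed. This leads to a ``fixing lemma'', which corrects errors of order $q^{-r}$ in the edge weights. Second, a random construction and the fixing lemma handle a clique with a matching removed, and induction extends this to $m$ matchings. Third, a counting argument based on exploration orderings shows that a random set of $O(q)$ vertices usually induces a hypergraph of this kind. These decompositions are then concatenated, and the fixing lemma is applied again.

Each matching costs a constant factor in the size of the sample, so $m$ is kept bounded. The third stage must nonetheless fail with probability only $O(q^{-r})$, and this is where the factor $q^{\varepsilon}$ is lost.

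\subsection{On the Ideas in Our Proof}

We construct, in one step, a random clique of $G$ that contains all edges with \emph{exactly} the same probability. No intermediate family of hypergraphs is needed.

Our starting point is~\cite[Lemma~3.1]{DLP25}, where inclusion--exclusion produces a random proper subset of a single missing edge that otherwise behaves as if its vertices were chosen independently. We apply inclusion--exclusion to all the missing edges at once. For graphs, this construction goes back to Shearer's work on the local lemma~\cite{S85}; see also Scott and Sokal~\cite{SS05}. The resulting weights have the right marginals by design, and the issue is whether they are non-negative.

To show that they are, we encode cliques as words of length $k=128q$ whose letters are vertices or blanks. Each weight is then a positive multiple of the ``probability'' of violating no constraint under a \emph{signed} product measure. Each constraint meets $O_r(k^{r-1})$ others, which accounts for the exponent $r-1$. The usual proof of the local lemma of Erd\H{o}s and Lov\'asz~\cite{EL75} uses monotonicity of probability, which signed measures lack. Our key observation is that the degree condition makes up for this: a constraint remains unlikely to be violated even after all but one of its letters have been fixed. Related inductions with signed or complex weights are familiar from the study of zeros of partition functions~\cite{B16,GMPST,LY26,SS05}. The local lemma for genuine probability measures was used by Lu and Sz\'ekely~\cite{LS07} to find $K_q^r$-factors under a degree condition of the same order as ours.

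Our random clique has fewer than $q$ vertices with exponentially small probability, so like~\cite{DLP25,M19} we need a fixing lemma. Ours takes a few lines using linear programming duality, a standard tool in this area (see e.g.~\cite{DHLP26,DP26}). An alternating sum isolates a single edge, much as the edge-gadgets of~\cite{BKLMO} do.

\subsection{Organization of the Paper}

Section~\ref{sec:Fixing} contains the fixing lemma and Section~\ref{sec:Local} the signed local lemma. In Section~\ref{sec:Sampling}, we construct the random clique and deduce Theorem~\ref{thm:Main}. The only outside result used in these sections is Farkas' Lemma.

\section{Random Halving and a Fixing Lemma}\label{sec:Fixing}

A \emph{clique} of an $r$-graph is a set of vertices all of whose $r$-subsets are edges. In particular, every set of fewer than $r$ vertices is a clique. We use Farkas' Lemma in the following form: if a real linear system $Mu=b$ has no solution $u\ge 0$, then some vector $w$ satisfies $M^{\mathsf T}w\ge 0$ and $b^{\mathsf T}w<0$.

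\begin{lem}[Fixing]\label{lem:Fixing}
Let $k\ge q>r\ge 2$ be integers. Let $X$ be a random clique of an $r$-graph $G$ with $|X|\le k$, and let $Y$ be a uniformly random subset of $X$. Suppose that for some $p>0$, every edge $f$ of $G$ satisfies
\[\Prob{f\subseteq Y}=p\qquad\text{and}\qquad \Prob{\,|Y|<q\mid f\subseteq Y}\le \frac{1}{2\binom kr}.\]
Then $G$ has a fractional $K_q^r$-decomposition.
\end{lem}

\begin{proof}
Suppose not. By Farkas' Lemma, there is $w:E(G)\to\mathbb R$ with $\sum_f w(f)<0$ such that $w(S):=\sum_{f\subseteq S}w(f)$ is non-negative for every clique $S$ of size $q$. Summing over $q$-subsets, we see that $w(S)\ge 0$ for all larger cliques too. Hence
\[|w(Y)|\le w(Y)+2\cdot\mathbf 1_{\{|Y|<q\}}\sum_{f\subseteq Y}|w(f)|.\]
Let $\|w\|:=\sum_f|w(f)|$. Since $\Expect{w(Y)}=p\sum_f w(f)<0$, taking expectations gives
\begin{equation}\label{eq:Upper}
\binom kr\cdot\Expect{\,|w(Y)|\,}<p\,\|w\|.
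\end{equation}

On the other hand, once $X$ is given, every edge $f\subseteq X$ satisfies
\[\Expect{(-1)^{|f\setminus Y|}\,w(Y)\;\middle|\; X}=2^{-r}w(f).\]
Indeed, $f$ itself contributes $2^{-r}w(f)$. Any other edge misses some $v\in f$, and its contribution cancels when we toggle whether $v\in Y$. Thus $2^{-r}|w(f)|\le \Expect{\,|w(Y)|\mid X}$. As $X$ contains at most $\binom kr$ edges,
\[p\,\|w\|=\mathbb E\bigg[\sum_{f\subseteq X}2^{-r}|w(f)|\bigg]\le \binom kr\cdot\Expect{\,|w(Y)|\,},\]
which contradicts~\eqref{eq:Upper}.
\end{proof}

\section{A Signed Local Lemma}\label{sec:Local}

For the rest of the paper, let $k\ge r\ge 2$ be integers, let
\[d:=\frac{1}{8rk^{r-1}},\]
and let $G$ be an $r$-graph on $n\ge r$ vertices with $\delta_{r-1}(G)\ge(1-d)n$. A \emph{non-edge} is an $r$-subset of $V(G)$ that is not an edge. Every $(r-1)$-set lies in at most $dn-r+1$ non-edges; in particular, $dn-r+1\ge 0$.

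\begin{definition}
A \emph{word} is an element $x$ of $(V(G)\cup\{*\})^k$, where the letter $*$ is called a \emph{blank}. We write $|x|$ for the number of non-blank positions of $x$, and $y\succeq x$ if $y_i=x_i$ whenever $x_i\ne *$. A word is \emph{good} if its non-blank letters are distinct and form a clique of $G$.

A \emph{constraint} is a subset of $[k]$ of size $2$ or $r$, and $\mc A$ is the set of all constraints. A word $x$ \emph{violates} $A\in\mc A$ if $x$ has no blank in $A$, and either $\{x_i:i\in A\}$ is a non-edge, or $|A|=2$ and the two letters of $x$ in $A$ are equal. Otherwise $x$ \emph{satisfies} $A$.
\end{definition}

So a word is good if and only if it satisfies every constraint. We need two properties of the constraints.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Each position lies in at most $k^{r-1}$ constraints. Consequently, $|\mc A|\le k^r/2$.
\item\label{P2} However we place vertices in all but one position of a constraint, at most $dn$ choices of vertex for the last position violate it. (At most one choice violates it by equality, and at most $dn-r+1$ complete a non-edge.)
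\end{enumerate}

Give the letters the signed weights $\mu(*):=2$ and $\mu(v):=-1/n$ for $v\in V(G)$, and note that these sum to $1$. For $\mc F\subseteq\mc A$ and a word $x$, let
\[Z_{\mc F}(x):=\sum_{\substack{y\succeq x\\ y\text{ satisfies all }A\in\mc F}}\ \prod_{i:\,x_i=*}\mu(y_i).\]
One may think of $Z_{\mc F}(x)$ as the signed probability of satisfying $\mc F$ when the blanks of $x$ are independently replaced by letters drawn from $\mu$. In particular, $Z_\emptyset(x)=1$.

\begin{lem}[Signed Local Lemma]\label{lem:Local}
For every $\mc F\subseteq\mc A$ and every word $x$,
\begin{enumerate}
\item\label{L1} $Z_{\mc F}(x)\ge 0$;
\item\label{L2} $Z_{\mc F}(x)\le(1+2d)\,Z_{\mc F\setminus\{A\}}(x)$ for every $A\in\mc F$;
\item\label{L3} $Z_{\mc F}(x)\ge(1-2d)\,Z_{\mc F\setminus\{A\}}(x)$ for every $A\in\mc F$ in which $x$ has a blank.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $|\mc F|$, for all words simultaneously. The case $\mc F=\emptyset$ is clear. So let $A\in\mc F$, let $\mc F':=\mc F\setminus\{A\}$, and let $B:=\{i\in A:x_i=*\}$. If $B=\emptyset$, then $Z_{\mc F}(x)$ equals $0$ or $Z_{\mc F'}(x)$, according to whether or not $x$ violates $A$. As $Z_{\mc F'}(x)\ge 0$, we are done in this case.

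Suppose that $B\ne\emptyset$. Let $W$ be the set of words that violate $A$ and are obtained from $x$ by placing vertices in the positions of $B$. By~\ref{P2}, we have $|W|\le dn^{|B|}$. Grouping the words counted by $Z_{\mc F'}(x)$ but not by $Z_{\mc F}(x)$ according to their letters in $B$, we obtain
\begin{equation}\label{eq:Difference}
Z_{\mc F'}(x)-Z_{\mc F}(x)=\left(-\frac1n\right)^{|B|}\sum_{y\in W}Z_{\mc F'}(y).
\end{equation}

Fix $y\in W$, and let $\mc F''$ consist of the constraints of $\mc F'$ that are disjoint from $B$. The letters in $B$ are irrelevant to $\mc F''$ and $\mu$ sums to $1$, so $Z_{\mc F''}(y)=Z_{\mc F''}(x)$. By~\ref{P1}, there are at most $D:=rk^{r-1}$ constraints in $\mc F'\setminus\mc F''$, and $x$ has a blank in each of them. We remove them one at a time using~\ref{L2} for $y$, and then restore them one at a time using~\ref{L3} for $x$. All the families involved are smaller than $\mc F$, so by induction,
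\[0\le Z_{\mc F'}(y)\le(1+2d)^D Z_{\mc F''}(y)=(1+2d)^D Z_{\mc F''}(x)\le\left(\frac{1+2d}{1-2d}\right)^{D}Z_{\mc F'}(x)\le 2Z_{\mc F'}(x).\]
The last step holds because $\big(\frac{1-2d}{1+2d}\big)^D\ge(1-4d)^D\ge 1-4dD=\frac12$. Now~\eqref{eq:Difference} gives
\[|Z_{\mc F'}(x)-Z_{\mc F}(x)|\le 2d\cdot Z_{\mc F'}(x),\]
and all three statements follow.
\end{proof}

\section{A Random Clique and the Proof of the Main Result}\label{sec:Sampling}

\subsection{A Random Clique}

Let $\pi(x):=2^{-k}n^{-|x|}$. This is the distribution of a word with independent letters, each of which is blank with probability $1/2$ and is otherwise a uniformly random vertex. Under $\pi$, the event $x\succeq z$ has probability $(2n)^{-|z|}$. We now show that a distribution supported on good words can reproduce this probability for every good $z$.

\begin{lem}[Sampling]\label{lem:Sampling}
There is a probability distribution $\phi$ on the good words such that
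\begin{enumerate}
\item\label{S1} $\sum_{x\succeq z}\phi(x)=(2n)^{-|z|}$ for every good word $z$, and
\item\label{S2} $\phi(x)\le \ee^{k/16}\,\pi(x)$ for every word $x$.
\end{enumerate}
\end{lem}

\begin{proof}
For every word $x$, define
\[\phi(x):=\pi(x)\,Z_{\mc A}(x)=\sum_{\text{good }y\succeq x}(-1)^{|y|-|x|}\,(2n)^{-|y|}.\]
The sum is empty unless $x$ is good. By Lemma~\ref{lem:Local} and~\ref{P1},
\[0\le Z_{\mc A}(x)\le(1+2d)^{|\mc A|}\le \ee^{dk^r}=\ee^{k/(8r)}\le\ee^{k/16},\]
so $\phi$ is non-negative and satisfies~\ref{S2}. For a good word $z$, we have
\[\sum_{x\succeq z}\phi(x)=\sum_{\text{good }y\succeq z}(2n)^{-|y|}\sum_{x:\,y\succeq x\succeq z}(-1)^{|y|-|x|}=(2n)^{-|z|},\]
since the inner sum vanishes unless $y=z$. This proves~\ref{S1}. Taking $z$ to be the all-blank word shows that $\phi$ has total mass $1$.
\end{proof}

\subsection{Proof of the Main Result}

It remains to check that this distribution meets the hypotheses of the fixing lemma.

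\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $k:=128q$, so that the hypothesis of the theorem reads $\delta_{r-1}(G)\ge(1-d)n$. Draw a word $x$ from the distribution $\phi$ of Lemma~\ref{lem:Sampling}, and obtain $y$ from $x$ by replacing each letter with a blank independently with probability $1/2$. Let $X$ and $Y$ be the sets of vertices appearing in $x$ and $y$. Since $x$ is good, $X$ is a clique of size at most $k$, the set $Y$ is a uniformly random subset of $X$, and $|Y|=|y|$.

Fix an edge $f$. The event $f\subseteq Y$ is the disjoint union of the events $y\succeq z$, where $z$ ranges over the $k!/(k-r)!$ words that contain each vertex of $f$ once and are otherwise blank. Each such $z$ is good, so Lemma~\ref{lem:Sampling}\ref{S1} gives $\Prob{y\succeq z}=(4n)^{-r}$. Hence $\Prob{f\subseteq Y}$ is positive and does not depend on $f$.

Had $x$ been drawn from $\pi$, the letters of $y$ would be independent, each equal to any given vertex with probability $1/(4n)$. By Lemma~\ref{lem:Sampling}\ref{S2}, each $z$ as above therefore satisfies
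\[\Prob{y\succeq z\text{ and }|y|<q}\le \ee^{k/16}\,(4n)^{-r}\,\Prob{r+\mathrm{Bin}(k-r,\tfrac14)<q}\le \ee^{k/16}\,(4n)^{-r}\,\Prob{N<q},\]
where $N\sim\mathrm{Bin}(k,\frac14)$. By Markov's inequality, $\Prob{N<q}\le 2^q\,\Expect{2^{-N}}=2^q(7/8)^k\le 2^q\ee^{-k/8}$. Summing over $z$ and dividing by $\Prob{f\subseteq Y}$, we find that
\[\Prob{\,|Y|<q\mid f\subseteq Y}\le 2^q\ee^{-k/16}=\left(\frac{2}{\ee^{8}}\right)^q\le\frac{1}{(256\ee)^q}\le\frac{1}{2\binom kr},\]
where we used that $\ee^7>512$ and that $\binom kr\le\binom kq\le(128\ee)^q$. By Lemma~\ref{lem:Fixing}, $G$ has a fractional $K_q^r$-decomposition.
\end{proof}

\end{document}
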